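# Rainbow path covers: a linear bound for all graphs, and the sharp constant for unbounded minimum degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the edges of every properly edge-coloured $n$-vertex graph of minimum degree $\delta\ge1$ can be covered by at most $(\frac12+O(\delta^{-1/8}))n$ rainbow paths. Liu, Xu and Yang obtained the bound $(\frac12+o(1))n$ when $\delta=\Omega(n)$. We obtain it whenever $\delta\to\infty$, which is the weakest possible condition on $\delta$. It follows that $O(n)$ rainbow paths suffice for every graph, answering a question of Bonamy, Botler, Dross, Naia and Skokan. We also determine the rainbow Turán number of long paths asymptotically.

## 1. Introduction

Graphs are finite and simple. Let $c$ be a proper edge-colouring of an $n$-vertex graph $G$. A path is *rainbow* if its edges have distinct colours. Let $\operatorname{rpc}(G,c)$ be the least number of rainbow paths, not necessarily edge-disjoint, whose union contains $E(G)$.

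### Previous results

Bonamy, Botler, Dross, Naia and Skokan [1] asked whether $\operatorname{rpc}(G,c)=O(n)$ always holds. To our knowledge, the best general bound so far was the greedy bound $O(n\log n)$.

Liu, Xu and Yang [8, Theorem 1.1] proved that, for every fixed $\alpha>0$,
$$\delta(G)\ge\alpha n\quad\Longrightarrow\quad \operatorname{rpc}(G,c)\le(1+o(1))\,n/2 .$$
They also treated complete multipartite graphs. Linear bounds are known for several random graph models as well; see the references in [8].

### New results

All implicit constants in this paper are absolute.

**Theorem 1.** *There is an absolute constant $C$ with the following property. For every properly edge-coloured $n$-vertex graph $G$ and every real $k\ge1$, the edges whose ends both have degree at least $k$ can be covered by at most $(\frac12+Ck^{-1/8})n$ rainbow paths of $G$. In particular, if $G$ has minimum degree $\delta\ge1$, then*
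$$\operatorname{rpc}(G,c)\le\Big(\frac12+\frac{C}{\delta^{1/8}}\Big)n .$$

Thus the hypothesis $\delta\ge\alpha n$ of [8] can be replaced by $\delta\to\infty$, however slowly. No regularity, connectivity or maximum-degree assumption is needed. Taking $k=1$ answers the question of [1].

**Corollary 2.** *The edges of every properly edge-coloured $n$-vertex graph can be covered by $O(n)$ rainbow paths.*

Theorem 1 is best possible apart from the values of $C$ and of the exponent, which we have not optimised. Indeed, for even $\delta$, counting edges shows that $K_{\delta+1}$ needs at least $(\delta+2)/2$ paths. A disjoint union of such cliques therefore needs $(\frac12+\frac1{2\delta+2})n$ paths.

We also prove a fractional bound with no error term. For $F\subseteq E(G)$, a *fractional cover* of $F$ assigns nonnegative weights to the rainbow paths of $G$ so that the paths through each edge of $F$ have total weight at least $1$. The paths may use edges outside $F$. Let $\tau(F)$ be the minimum total weight of a fractional cover.

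**Theorem 3.** *Every properly edge-coloured $n$-vertex graph satisfies $\tau(E(G))\le n$.*

These results apply to a problem of Keevash, Mubayi, Sudakov and Verstraëte [7]. Let $\operatorname{ex}^*(n,P_L)$ be the maximum number of edges in a properly edge-coloured $n$-vertex graph with no rainbow path of $L$ edges. The best general upper bound we know of is
$$\operatorname{ex}^*(n,P_L)<\Big(\frac{9(L-1)}7+2\Big)n,$$
due to Ergemlidze, Győri and Methuku [4]. Bucić, Frederickson, Müyesser, Pokrovskiy and Yepremyan [3] found a rainbow path of length $(1-o(1))d$ in every properly coloured $d$-*regular* graph. Wilson [10] extended this to regular digraphs. For large complete graphs, see [2].

**Corollary 4.** *Every properly edge-coloured graph of average degree $d$ has a rainbow path with at least $\max\{d/2,\ d-O(d^{7/8})\}$ edges. Consequently,*
$$\operatorname{ex}^*(n,P_L)\le\min\Big\{L-1,\ \frac L2+O(L^{7/8})\Big\}\,n .$$

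Disjoint copies of $K_L$ give $\operatorname{ex}^*(n,P_L)\ge(L/2-1)n$ for $n\ge L^2$, so the coefficient $1/2$ is sharp.

### Method

We encode rainbow paths as directed paths in an acyclic digraph. Its states record a current vertex and a set of unavailable vertices and colours. A nonnegative flow in this digraph gives a fractional cover.

We start from a flow that never changes its current vertex, and add explicit circulations that force it across the edges of $G$ (Section 3). The resulting signed flow has only a small negative part. This shows that a well-spread random edge set of density $\rho$ has a fractional cover of weight about $\rho n/2$ (Section 4). We then repeatedly sample a few paths from a fractional cover of the uncovered edges (Section 5). The uncovered set stays well spread, because a rainbow path has at most two edges at each vertex and at most one of each colour.

The underlying symmetry exchanges the roles of the two ends of an edge. It is related to the "pedestrian" argument for increasing trails (see [11]) and to the recent permutation-counting proof of the Erdős–Sós conjecture [6]. Sampling in small rounds follows the idea of Rödl's nibble [9]. None of these results is used in the proofs.

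## 2. Preliminaries

For real $a$, write $a^+=\max\{a,0\}$ and $a^-=\max\{-a,0\}$. We use the inequality
$$a^+\le\lambda^{-1}e^{\lambda a}\qquad(\lambda>0).\tag{1}$$

### An exponential moment bound

A finite family of functions of independent random variables is *read-two* if each of the independent variables is an argument of at most two of the functions.

**Lemma 5.** *Let $(\xi_i)$ be a read-two family with $|\xi_i|\le\frac12$. Then*
$$\mathbb E\exp\Big(\sum_i\xi_i\Big)\le\exp\Big(\sum_i\mathbb E\xi_i+2\sum_i\mathbb E\xi_i^2\Big).\tag{2}$$
*In particular, if $0\le\xi_i\le b\le\frac12$, then*
$$\mathbb E\exp\Big(\sum_i\xi_i\Big)\le\exp\Big((1+2b)\sum_i\mathbb E\xi_i\Big).\tag{3}$$

*Proof.* A read-two family of nonnegative functions $f_i$ satisfies $\mathbb E\prod f_i\le\prod(\mathbb Ef_i^2)^{1/2}$. This is a special case of Finner's inequality [5], and follows by applying Cauchy–Schwarz to one variable at a time. Take $f_i=e^{\xi_i}$. Since $e^a\le1+a+a^2$ for $|a|\le1$, we have $\mathbb Ee^{2\xi_i}\le\exp(2\mathbb E\xi_i+4\mathbb E\xi_i^2)$. This gives (2), and (3) follows from $\xi_i^2\le b\xi_i$. ∎

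### The state digraph

Fix $G=(V,E)$ and a proper colouring $c$. Degrees $d(x)$ and neighbourhoods $N(x)$ always refer to $G$. For $F\subseteq E$, let $\vec F$ be the set of ordered pairs $(x,y)$ with $xy\in F$.

Let $R$ be the disjoint union of $V$ and $c(E)$, and call its elements *resources*. For $(x,y)\in\vec E$, put
$$A_{xy}=\{y,\,c(xy)\}.$$
These are the resources consumed by a step from $x$ to $y$. Properness gives the following fact.

> **(P)** If $y,z$ are distinct neighbours of $x$, then $A_{xy}$ is disjoint from $A_{xz}\cup A_{zx}=\{x,z,c(xz)\}$.

A *state* is a pair $(x,U)$ with $x\in V$ and $x\in U\subseteq R$. For any $S\subseteq R$, write $[x,S]$ for the state $(x,S\cup\{x\})$. The state digraph has the following arcs, for all $S\subseteq R$:

- the *idle arc* $I_{x,r}(S)$ from $[x,S\setminus\{r\}]$ to $[x,S\cup\{r\}]$, for $x\in V$ and $r\in R\setminus\{x\}$;
- the *move* $M_{xy}(S)$ from $[x,S\setminus A_{xy}]$ to $[y,S\cup A_{yx}]$, for $(x,y)\in\vec E$.

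Different sets $S$ may describe the same arc. Every arc strictly enlarges the second coordinate of the state, so the digraph is acyclic. A move from $x$ to $y$ adds $y$ and $c(xy)$ to that coordinate, and both were absent before. Hence **the moves on any directed path of states form a rainbow path in $G$**, possibly with no edges.

A *chain* is a formal real linear combination of arcs. It is *nonnegative* if all its coefficients are. The boundary of an arc from $s$ to $s'$ is the formal difference $s'-s$. Extend this linearly to a map $\partial$ on chains. Write $\|\cdot\|$ for the sum of the absolute values of the coefficients.

**Lemma 6.** *Let $\Phi$ be a nonnegative chain and let $\beta>0$. Suppose that, for every $xy\in F$, the moves along $xy$ in the two directions have total coefficient at least $\beta$ in $\Phi$. Then $\tau(F)\le\|\partial\Phi\|/(2\beta)$.*

*Proof.* If $\Phi\ne0$, take a maximal directed path in its support, and let $a$ be the least coefficient on this path. No arc of the support enters its first state or leaves its last state. Subtracting $a$ times the path therefore reduces $\|\partial\Phi\|$ by exactly $2a$, and it shrinks the support.

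Iterating writes $\Phi$ as a nonnegative combination of directed paths with total weight $\|\partial\Phi\|/2$. The corresponding rainbow paths cover each edge of $F$ with weight at least $\beta$. Divide the weights by $\beta$. ∎

## 3. Circulations

Fix $t\in(0,1)$. Let $S\subseteq R$ contain each resource independently with probability $t$, and write $\mathbb E_t$ for expectation over $S$. We abbreviate $I_{x,r}(S)$ and $M_{xy}(S)$ to $I_{x,r}$ and $M_{xy}$.

Expectations of formal linear combinations are taken coefficientwise. We write $f\equiv g$ when $\mathbb E_tf=\mathbb E_tg$. A function of $S$ *ignores* $A\subseteq R$ if it depends only on $S\setminus A$.

For $r\in R$ and $(x,y)\in\vec E$, define
$$\ell_r=\frac{\mathbf 1[r\in S]}{2t}+\frac{\mathbf 1[r\notin S]}{2(1-t)},\qquad
\sigma_{xy}=\frac{\mathbf 1[A_{xy}\subseteq S]}{t^2},\qquad
u_{xy}=\sigma_{xy}-\frac{\mathbf 1[A_{xy}\cap S=\varnothing]}{(1-t)^2}.$$
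Then $\mathbb E_t\ell_r=\mathbb E_t\sigma_{xy}=1$ and $\mathbb E_tu_{xy}=0$. We use four kinds of random chains:
$$\begin{aligned}
B_x&=\sum_{r\in R\setminus\{x\}}I_{x,r}&&(x\in V),\\
J_{z,A}&=\ell_{r'}I_{z,r}+\ell_rI_{z,r'}&&(z\in V,\ A=\{r,r'\}\subseteq R\setminus\{z\},\ r\ne r'),\\
T_{xy}&=M_{xy}-J_{x,A_{xy}}&&((x,y)\in\vec E),\\
Q_{xyz}&=u_{xy}T_{xz}+\sigma_{xz}J_{x,A_{xy}}-\sigma_{zx}J_{z,A_{xy}}\quad&&(y,z\in N(x),\ y\ne z).
\end{aligned}$$

Informally, $B_x$ supplies idle flow at $x$. The chain $T_{xy}$ creates a move and pays for it with idle flow at $x$. The chain $Q_{xyz}$ transfers that payment from $x$ to its neighbour $z$.

**Lemma 7.** *Let $h$ be a real function of $S$.*

1. *For $0\le a<b\le1$, we have $\big\|\int_a^b\mathbb E_t\,\partial B_x\,dt\big\|\le2$.*
2. *If $h$ ignores $A_{xy}$ and $z\ne y$, then $h\,\partial J_{z,A_{xy}}\equiv h\,u_{xy}[z,S]$.*
3. *If $h$ ignores $\{x,y,c(xy)\}$, then $h\,\partial T_{xy}\equiv h\,(\sigma_{yx}[y,S]-\sigma_{xy}[x,S])$. In particular, $h\,\partial(T_{xy}+T_{yx})\equiv0$.*
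4. *$\partial Q_{xyz}\equiv0$.*

*Proof.* (1) The vector $\mathbb E_t[x,S]$ is multilinear in the inclusion probabilities of the resources. By the chain rule,
$$\frac{d}{dt}\mathbb E_t[x,S]=\sum_{r\ne x}\mathbb E_t\big([x,S\cup\{r\}]-[x,S\setminus\{r\}]\big)=\mathbb E_t\,\partial B_x .$$
The integral is therefore a difference of two probability vectors.

(2) Write $A=A_{xy}=\{r,r'\}$ and condition on $S\setminus A=S_0$. This fixes $h$. For $U\subseteq A$, put $s_U=[z,S_0\cup U]$. The conditional expectation of $\partial J_{z,A}$ is
$$\tfrac12(s_{\{r\}}-s_\varnothing)+\tfrac12(s_A-s_{\{r'\}})+\tfrac12(s_{\{r'\}}-s_\varnothing)+\tfrac12(s_A-s_{\{r\}})=s_A-s_\varnothing .$$
This is also the conditional expectation of $u_{xy}[z,S]$.

(3) The computation in (2) gives
$$h\,\partial J_{x,A_{xy}}\equiv h\,\big([x,S\cup A_{xy}]-[x,S\setminus A_{xy}]\big).$$
Subtracting this from $h\,\partial M_{xy}$ gives
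$$h\,\partial T_{xy}\equiv h\,\big([y,S\cup A_{yx}]-[x,S\cup A_{xy}]\big).$$
Conditioning on $S\setminus A_{xy}$ shows that $h\,[x,S\cup A_{xy}]\equiv h\,\sigma_{xy}[x,S]$. The same holds with $x$ and $y$ exchanged.

(4) By (P), $u_{xy}$ ignores $\{x,z,c(xz)\}$, while $\sigma_{xz}$ and $\sigma_{zx}$ ignore $A_{xy}$. Parts (2) and (3) give
$$\partial Q_{xyz}\equiv u_{xy}\big(\sigma_{zx}[z,S]-\sigma_{xz}[x,S]\big)+\sigma_{xz}u_{xy}[x,S]-\sigma_{zx}u_{xy}[z,S]=0.\qquad∎$$

Theorem 3 is the simplest application of these identities.

*Proof of Theorem 3.* Put $f(t)=2\min\{t,1-t\}$ and
$$\Psi=\sum_{x\in V}B_x+f(t)\sum_{(x,y)\in\vec E}T_{xy}.$$
For fixed $x$, the sets $A_{xy}$ are pairwise disjoint. So the coefficient of $I_{x,r}$ in $\Psi$ is either $1$ or $1-f(t)\ell_{r'}$ for some $r'$, and both are nonnegative. Hence $\Phi=\int_0^1\mathbb E_t\Psi\,dt$ is a nonnegative chain.

By Lemma 7(1) and (3), $\|\partial\Phi\|\le2n$. The moves along each edge have total coefficient $2\int_0^1f(t)\,dt=1$. Apply Lemma 6. ∎

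## 4. Fractional covers of spread edge sets

For $r\in R$, let $E_r$ be the set of edges incident with $r$ if $r$ is a vertex, and the set of edges of colour $r$ if $r$ is a colour.

**Definition.** A random set $F\subseteq E$ is *$(\rho,b)$-spread* if, for every $r\in R$ and all numbers $a_e\in[0,b]$ $(e\in E_r)$,
$$\mathbb E\exp\Big(\sum_{e\in F\cap E_r}a_e\Big)\le\exp\Big(\rho\sum_{e\in E_r}a_e\Big).$$

Every set is $(1,b)$-spread. The property is preserved when $b$ is decreased or when edges are removed from $F$ in any manner.

**Proposition 8.** *Let $0<\eta\le\frac14$ and $0<\rho\le1$. Let $F\subseteq E$ be a $(\rho,\eta^2)$-spread random set such that both ends of every edge of $F$ have degree at least $\eta^{-7}$ in $G$. Then*
$$\mathbb E\,\tau(F)\le\Big(\frac\rho2+O(\eta)\Big)n .$$

*Proof.* For $z\in V$, put
$$m(z)=(1+\eta)\rho\sum_{x\in N(z)}\frac1{d(x)}+13\eta .$$
Exchanging the order of summation gives
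$$\sum_zm(z)\le(\rho+14\eta)n.\tag{4}$$

**Step 1: a signed chain.** Fix an outcome of $F$ and a number $t\in[\eta,1-\eta]$. Take $S$ as in Section 3, independently of $F$. For $(x,z)\in\vec E$, let
$$W_{xz}=\frac1{d(x)}\sum_{y\ne z:\ xy\in F}u_{xy}.$$
By (P), $W_{xz}$ ignores $\{x,z,c(xz)\}$. Define
$$\Psi=\sum_xm(x)B_x+\sum_{(x,y)\in\vec F}\Big(T_{xy}+\frac1{d(x)}\sum_{z\in N(x)\setminus\{y\}}Q_{xyz}\Big)+\sum_{(x,z)\in\vec E}W_{xz}^-\,(T_{xz}+T_{zx}).$$
The set $\vec F$ contains both orientations of each edge of $F$. Thus Lemma 7(3) and (4) give
$$\partial\Psi\equiv\sum_xm(x)\,\partial B_x.\tag{5}$$

We now expand $\Psi$. The first terms of the chains $Q_{xyz}$ contribute $\sum_{(x,z)\in\vec E}W_{xz}T_{xz}$. Since $W+W^-=W^+$, the total coefficient of $T_{xy}$ is $\mathbf 1[xy\in F]+W_{xy}^++W_{yx}^-$. Hence
$$\Psi=\sum_{(x,y)\in\vec E}\big(\mathbf 1[xy\in F]+W_{xy}^++W_{yx}^-\big)M_{xy}+\sum_{z\in V}\sum_{r\ne z}\big(m(z)-X_{z,r}-Y_{z,r}\big)I_{z,r},\tag{6}$$
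where $X$ and $Y$ are as follows.

The quantity $X_{z,r}$ collects the last terms of the chains $Q_{xyz}$. Let
$$\mathcal P_{z,r}=\{(x,y)\in\vec E:\ z\in N(x)\setminus\{y\},\ r\in A_{xy}\}.$$
For a pair $(x,y)$ in this set, let $r'(x,y)$ be the element of $A_{xy}$ other than $r$. Then
$$X_{z,r}=\sum_{(x,y)\in\mathcal P_{z,r}\cap\vec F}\frac{\sigma_{zx}\,\ell_{r'(x,y)}}{d(x)}.\tag{7}$$

The quantity $Y_{x,r}$ collects the idle parts of the chains $T_{xy}$ and the middle terms of the chains $Q_{xyz}$. It is zero unless $A_{xy}=\{r,r'\}$ for some $y\in N(x)$ and some $r'$. In that case $y$ is unique by (P), and
$$Y_{x,r}=\ell_{r'}\big(Z_{xy}+W_{xy}^++W_{yx}^-\big),\qquad
Z_{xy}=\mathbf 1[xy\in F]\Big(1-\frac1{d(x)}\sum_{z\in N(x)\setminus\{y\}}\sigma_{xz}\Big).\tag{8}$$

Only the idle coefficients in (6) can be negative. The next two steps bound their negative parts. We use throughout that
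$$0\le\ell_r\le(2\eta)^{-1},\qquad 0\le\sigma_{xy}\le\eta^{-2}.$$

**Step 2: for every outcome of $F$ and every $t\in[\eta,1-\eta]$,**
$$\sum_{x,r}\mathbb E_t\,(Y_{x,r}-2\eta)^+=O(\eta n).\tag{9}$$

Let $d\ge\eta^{-7}$. Suppose that $U=d^{-1}\sum_i\xi_i$, where the sum has at most $d$ independent terms satisfying
$$\mathbb E\xi_i=0,\qquad|\xi_i|\le\eta^{-2},\qquad\mathbb E\xi_i^2\le2\eta^{-2}.$$
Put $\lambda=\eta^4d/8$. Applying (2) to the variables $\eta^4\xi_i/8$ gives $\mathbb Ee^{\lambda U}\le\exp(\eta^6d/16)$. Moreover, $\lambda^{-1}\le8\eta^3\le2\eta$ and $\eta^6d\ge d^{1/7}$. By (1),
$$\mathbb E(U-\eta^2)^+\le\lambda^{-1}e^{-\eta^6d/16}\le2\eta\,e^{-d^{1/7}/16}.\tag{10}$$

If $d(x)<\eta^{-7}$, then $x$ meets no edge of $F$, so $W_{xy}=Z_{xy}=0$ for all $y\in N(x)$.

Suppose that $d=d(x)\ge\eta^{-7}$. By (P), the variables $u_{xz}$ for $z\in N(x)$ are independent, and so are the variables $1-\sigma_{xz}$. Each of them satisfies the three conditions on $\xi_i$. Thus (10) applies to $W_{xy}$ and to $-W_{xy}$. When $xy\in F$, it also applies to
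$$Z_{xy}-\frac1d=\frac1d\sum_{z\in N(x)\setminus\{y\}}(1-\sigma_{xz}).$$
Since $1/d\le\eta^2$, the right side of (10) therefore bounds $\mathbb E_t(Z_{xy}-2\eta^2)^+$.

By (8), for $r\in A_{xy}$,
$$(Y_{x,r}-2\eta)^+\le\frac1{2\eta}\Big((Z_{xy}-2\eta^2)^++(W_{xy}-\eta^2)^++(-W_{yx}-\eta^2)^+\Big).$$
Each $(x,y)\in\vec E$ accounts for two values of $r$. So the left side of (9) is at most
$$6\sum_{x:\ d(x)\ge\eta^{-7}}d(x)\,e^{-d(x)^{1/7}/16}.$$
Each summand is $O(d(x)^{-1/7})=O(\eta)$. This proves (9).

**Step 3: for every $t\in[\eta,1-\eta]$, with expectation over both $F$ and $S$,**
$$\sum_{z,r}\mathbb E\,\big(X_{z,r}-(m(z)-2\eta)\big)^+=O(\eta n).\tag{11}$$

For integers $i\ge0$, put
$$D_i=2^i\eta^{-7},\qquad V_i=\{x:D_i\le d(x)<2D_i\},\qquad w_i(z)=\sum_{x\in N(z)\cap V_i}\frac1{d(x)}.$$
Let $\mathcal P^i_{z,r}$ consist of the pairs $(x,y)\in\mathcal P_{z,r}$ with $x\in V_i$. Let $X^i_{z,r}$ be the corresponding part of (7). Then $X_{z,r}=\sum_iX^i_{z,r}$.

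Fix $i,z,r$. We claim that, given $F$, the summands of $X^i_{z,r}$ form a read-two family. By (P), each $x$ is the first entry of at most one pair $(x,y)\in\mathcal P_{z,r}$. Its summand depends only on whether the three resources
$$x,\qquad c(xz),\qquad r'(x,y)$$
belong to $S$. Each of these is an injective function of $x$:

- This is trivial for $x$, and it follows from properness at $z$ for $c(xz)$.
- If $r$ is a vertex, then $r'(x,y)=c(xr)$, which is injective by properness at $r$.
- If $r$ is a colour, then $r'(x,y)$ is the partner of $x$ in the matching $E_r$.

The first function takes vertex values and the second takes colour values. So every resource affects at most two summands, as claimed.

The three resources of a summand are distinct by (P), so the summand has mean $1/d(x)$. Put $\lambda=\eta^4D_i$. After multiplication by $\lambda$, each summand lies in $[0,\eta/2]$. By (3),
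$$\mathbb E_t\exp(\lambda X^i_{z,r})\le\exp\Big((1+\eta)\lambda\sum_{(x,y)\in\mathcal P^i_{z,r}\cap\vec F}\frac1{d(x)}\Big).$$

Every pair in $\mathcal P^i_{z,r}$ is an orientation of an edge of $E_r$. The exponent on the right therefore has the form $\sum_{e\in F\cap E_r}a_e$, with numbers $a_e$ that do not depend on $F$ and satisfy
$$0\le a_e\le2(1+\eta)\eta^4\le\eta^2,\qquad\sum_{e\in E_r}a_e\le(1+\eta)\lambda\,w_i(z).$$
Since $F$ is $(\rho,\eta^2)$-spread, averaging over $F$ gives
$$\mathbb E\exp(\lambda X^i_{z,r})\le\exp\big(\lambda(1+\eta)\rho\,w_i(z)\big).$$
As $\eta\ge D_i^{-1/7}$, we have $\lambda\ge D_i^{3/7}\ge1$. By (1),
$$\mathbb E\Big(X^i_{z,r}-(1+\eta)\rho\,w_i(z)-D_i^{-1/7}\Big)^+\le\exp\big(-D_i^{2/7}\big).\tag{12}$$

The left side of (12) is zero when $\mathcal P^i_{z,r}$ is empty. The number of pairs $(z,r)$ for which this set is nonempty is at most $\sum_{x\in V_i}2d(x)^2\le8D_i^2|V_i|$.

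Also, $\sum_iD_i^{-1/7}=\eta/(1-2^{-1/7})<11\eta$, so
$$\sum_i\Big((1+\eta)\rho\,w_i(z)+D_i^{-1/7}\Big)\le m(z)-2\eta .$$
Summing (12) over $i,z,r$ now bounds the left side of (11) by
$$\sum_i8D_i^2\exp\big(-D_i^{2/7}\big)|V_i|=O\Big(\sum_iD_i^{-1/7}|V_i|\Big)=O(\eta n).$$
This proves (11).

**Step 4: removing the negative part.** Put $N_{z,r}=(X_{z,r}+Y_{z,r}-m(z))^+$. By (9) and (11),
$$\sum_{z,r}\mathbb E\,N_{z,r}=O(\eta n)\qquad\text{uniformly for }t\in[\eta,1-\eta].\tag{13}$$
For each outcome of $F$, equation (6) shows that
$$\Phi=\int_\eta^{1-\eta}\mathbb E_t\Big(\Psi+\sum_{z,r}N_{z,r}I_{z,r}\Big)dt$$
is a nonnegative chain. The moves along each edge of $F$ have total coefficient at least $2(1-2\eta)$ in $\Phi$. By (5) and Lemma 7(1),
$$\|\partial\Phi\|\le2\sum_zm(z)+2\int_\eta^{1-\eta}\sum_{z,r}\mathbb E_tN_{z,r}\,dt .$$
Apply Lemma 6 and average over $F$. Using (4) and (13), we obtain
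$$\mathbb E\,\tau(F)\le\frac{(\rho+O(\eta))n}{2(1-2\eta)}=\Big(\frac\rho2+O(\eta)\Big)n.\qquad∎$$

## 5. Proof of Theorem 1

For an edge $e=xy$, write $d(e)=\min\{d(x),d(y)\}$. At most $4^7n$ edges have $d(e)<4^7$, and each is itself a rainbow path. After enlarging $C$, it therefore suffices to treat $k\ge4^7$. Put
$$\theta=k^{-1/7}\le\tfrac14,\qquad\kappa=\theta-2\theta^2\ge\theta/2 .$$
For $j\ge0$, put
$$\rho_j=e^{-j\kappa},\qquad k_j=\max\{k,\rho_j^{-1/2}\},\qquad\eta_j=k_j^{-1/7}=\min\{\theta,\rho_j^{1/14}\}.$$

**The process.** Start with $F_0=\{e:d(e)\ge k\}$. Given $F_j$, do the following.

1. Choose, by a fixed rule, a fractional cover $(\omega_P)$ of $F_j$ with total weight $\tau(F_j)$.
2. Select each rainbow path $P$ independently with probability $1-e^{-\theta\omega_P}$. Let $F'_{j+1}$ be the set of edges of $F_j$ that lie on none of these paths.
3. Put $F_{j+1}=\{e\in F'_{j+1}:d(e)\ge k_{j+1}\}$, and *discard* the other edges of $F'_{j+1}$.

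The set $F_j$ is empty once $k_j>n$. So the selected paths, together with the discarded edges regarded as one-edge paths, cover $F_0$. We bound the expected size of this cover.

Conditional on the history up to $F_j$, each $e\in F_j$ belongs to $F'_{j+1}$ with probability
$$\exp\Big(-\theta\sum_{P\ni e}\omega_P\Big)\le e^{-\theta}.\tag{14}$$

**Each $F_j$ is $(\rho_j,\theta^2)$-spread.** This is trivial for $j=0$. Suppose it holds for $j$. Fix $r\in R$ and numbers $a_e\in[0,\theta^2]$ for $e\in E_r$, and condition on the history up to $F_j$.

A rainbow path contains at most two edges of $E_r$. Hence the variables $a_e\mathbf 1[e\in F'_{j+1}]$, for $e\in F_j\cap E_r$, form a read-two family in the independent path selections. By (3) and (14),
$$\mathbb E\Big[\exp\Big(\sum_{e\in F'_{j+1}\cap E_r}a_e\Big)\ \Big|\ \text{history}\Big]
\le\exp\Big((1+2\theta^2)e^{-\theta}\sum_{e\in F_j\cap E_r}a_e\Big)
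\le\exp\Big(\sum_{e\in F_j\cap E_r}e^{-\kappa}a_e\Big).$$
Take expectations and apply the induction hypothesis to the numbers $e^{-\kappa}a_e$. This shows that $F'_{j+1}$ is $(\rho_{j+1},\theta^2)$-spread, and so is its subset $F_{j+1}$.

**Selected paths.** We have $\eta_j\le\theta$, and every $e\in F_j$ has $d(e)\ge\eta_j^{-7}$. Thus Proposition 8 applies to $F_j$ with parameters $\rho_j$ and $\eta_j$. Since $1-e^{-a}\le a$, the expected total number of selected paths is at most
$$\theta\sum_{j\ge0}\mathbb E\,\tau(F_j)\le\frac n2\,\theta\sum_{j\ge0}\rho_j+O\Big(n\,\theta\sum_{j\ge0}\eta_j\Big).\tag{15}$$
For $a>0$, we have $\sum_{j\ge0}e^{-ja}\le1+1/a$. Therefore
$$\theta\sum_j\rho_j\le\theta+\frac1{1-2\theta}\le1+5\theta .$$
Also $\eta_j=\min\{\theta,\rho_j^{1/14}\}\le\theta^{7/8}\rho_j^{1/112}$, so
$$\theta\sum_j\eta_j\le\theta^{7/8}\Big(\theta+\frac{112\,\theta}{\kappa}\Big)\le225\,k^{-1/8}.$$
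Hence (15) is at most $(\frac12+O(k^{-1/8}))n$.

**Discarded edges.** Fix $e\in F_0$, and let $j\ge1$ be the first index with $k_j>d(e)$. The edge $e$ is discarded only if $e\in F'_j$. By (14), this has probability at most $e^{-j\theta}\le\rho_j$.

Since $k_j>d(e)\ge k$, we have $k_j=\rho_j^{-1/2}$, and so $\rho_j<d(e)^{-2}$. Charging each edge to an end of smaller degree bounds the expected number of discarded edges by
$$\sum_{e\in F_0}d(e)^{-2}\le\sum_{x:\ d(x)\ge k}\frac1{d(x)}\le\frac nk .$$

The cover therefore has expected size at most $(\frac12+O(k^{-1/8}))n$, and some outcome is no larger than this. This proves Theorem 1, and with it Corollary 2. ∎

## 6. Proof of Corollary 4

Let $G$ have average degree $d>0$, and let $p$ be the largest number of edges in a rainbow path. Summing the covering constraints over all edges gives $e(G)\le p\,\tau(E(G))$. By Theorem 3, $p\ge d/2$.

Next, take a minimal nonempty induced subgraph $H$ with $e(H)\ge\frac d2|V(H)|$. By minimality, $\delta(H)>d/2$. Theorem 1 applied to $H$ gives
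$$\frac d2\le\frac{e(H)}{|V(H)|}\le p\Big(\frac12+C\,(d/2)^{-1/8}\Big).$$
Hence
$$p\ge\frac{d}{1+4Cd^{-1/8}}\ge d-4Cd^{7/8}.$$

Finally, suppose that $p\le L-1$. The first bound gives $d\le2(L-1)$. The second then gives $d\le L+O(L^{7/8})$. Since $e(G)=dn/2$, the bounds on $\operatorname{ex}^*(n,P_L)$ follow. ∎
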